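# Pseudorandomness for Order-Invariant Computation

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to one $\log\log$ factor, the seed length needed to explicitly fool computations that can be carried out in small space in every order of their input. For read-once branching programs of length $n$ and width $w$, Nisan's generator achieves error $\epsilon$ with $O(\log n\cdot\log(nw/\epsilon))$ random bits. Nearly logarithmic seeds were known for particular order-invariant tests, most notably the Fourier shapes of Gopalan, Kane, and Meka. We give an explicit generator with seed length
$$O\big(\log n+\log(w/\epsilon)\log\log(w/\epsilon)\big)$$
that fools every function having width $w$ in every order. This includes all commutative branching programs. The same generator fools every function whose two-party communication complexity is $O(\log w)$ under every partition of its variables.

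Our bound also improves on the special cases. For halfspaces we obtain seed length $O(\log(n/\epsilon)\log\log(n/\epsilon))$, which removes one of the two $\log\log$ factors in the bound of Gopalan, Kane, and Meka. Finally, we show that a fully random hash function with $O(\log n)$-bit values, used by any order-invariant streaming algorithm with $S$ bits of memory, can be replaced by a seed of $O(S\log\log n)$ bits.

## 1 Introduction

Pseudorandom generators for small space are a basic tool in complexity theory and in the design of streaming algorithms. The standard model is the *read-once branching program* of width $w$. Such a program has $w$ states and reads symbols $x_1,\dots,x_n$ from an alphabet $\Sigma$ of size $m$. On reading $x_i$, it applies a map $T_{i,x_i}:[w]\to[w]$ to its state, and it accepts or rejects according to its final state. A generator $G$ is said to *$\epsilon$-fool* a function $f$ if the expectations of $f$ on the output of $G$ and on a uniform input differ by at most $\epsilon$. The generators of Nisan [Nis92] and of Impagliazzo, Nisan, and Wigderson [INW94] fool these programs with seed length $O(\log n\cdot\log(nmw/\epsilon))$. A random function needs only $O(\log(nmw/\epsilon))$.

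Many programs of interest have an additional property: the order in which the variables are read does not matter. This is true of sums in abelian groups, threshold functions of small integer sums, and mergeable sketches such as MinHash and HyperLogLog. In each case the maps $T_{i,\sigma}$ and $T_{j,\tau}$ commute for $i\ne j$, and we call such a program *commutative*. Order-invariance is what allows Nisan's generator to be used in a data stream at all, as Indyk observed [Ind06]. His argument, however, still pays the factor of $\log n$.

We work with a broader notion, based on the factorization norm from communication complexity [LS09]. For vectors $u,v$, we write $u\cdot v=\sum_r u_rv_r$.

**Definition 1.** Let $f:\Sigma^n\to\mathbb C$ and $A\subseteq[n]$. Define $\gamma_2(f,A)$ to be the least $\Gamma$ for which there are vector-valued functions $u,v$ such that, for all $x$,
$$f(x)=u(x_A)\cdot v(x_{[n]\setminus A}),\qquad \|u(x_A)\|_2\le1,\qquad\|v(x_{[n]\setminus A})\|_2\le\Gamma .$$
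Let $\gamma(f)=\max_{A}\gamma_2(f,A)$. A map $G:\{0,1\}^s\to\Sigma^n$ is a *$\delta$-generator* if it fools every $f$ with error at most $\delta\,\gamma(f)$.

If $f$ has width $w$ in every order, then $\gamma(f)\le\sqrt w$. If $f$ has a $c$-bit protocol for every partition of its variables between two players, then $\gamma(f)\le 2^c$.

A long line of work removes most of the factor $\log n$ for specific tests of this kind. It includes parities [NN93], combinatorial rectangles [GMRTV12, GY20], combinatorial shapes [GMRZ13], and halfspaces [MZ13]. The closest result to ours is due to Gopalan, Kane, and Meka [GKM18]. They fool *Fourier shapes*, which are products $\prod_i f_i(x_i)$ with $|f_i|\le1$, using $O(\log(nm/\epsilon)(\log\log(nm/\epsilon))^2)$ bits. Their generator therefore fools any test that is a combination of Fourier shapes with small total coefficient. Halfspaces are such tests, and Jayaram and Woodruff [JW18] treated linear sketches in the same way. In the algebraic setting, commutativity is known to reduce the exponent in the size of hitting sets from $\log n$ to $\log\log w$ [FSS14, GKS17].

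| Tests | Seed length | Citation |
|---|---|---|
| width $w$ in a fixed order | $O(\log n\cdot\log(nw/\epsilon))$ | [Nis92, INW94] |
| halfspaces | $O(\log n+\log^2(1/\epsilon))$ | [MZ13] |
| Fourier shapes, halfspaces | $O(\log(n/\epsilon)(\log\log(n/\epsilon))^2)$ | [GKM18] |
| width $w$ in every order | $O(\log n+\log(w/\epsilon)\log\log(w/\epsilon))$ | This work |
| $\log w$ bits of communication under every partition | $O(\log n+\log(w/\epsilon)\log\log(w/\epsilon))$ | This work |
| Fourier shapes | $O(\log n+\log(1/\epsilon)\log\log(1/\epsilon))$ | This work |
| halfspaces | $O(\log(n/\epsilon)\log\log(n/\epsilon))$ | This work |

**Figure 1:** Seed lengths over the binary alphabet. Commutative programs require $\Omega(\min\{n,\log(nw/\epsilon)\})$ bits (Theorem 3).

A general commutative program need not be diagonalizable, and a communication protocol comes with no algebraic structure. We know of no short expansion of either into Fourier shapes. To our knowledge, for polynomial width and inverse polynomial error, no explicit generator with seed length $o(\log^2n)$ was known for these classes. This raises the question of whether order-invariance alone is enough for a nearly optimal seed.

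### 1.1 Our Contributions

We show that it is. Our main result (Theorem 1) is an explicit $\delta$-generator with seed length
$$O\big(\log(nm)+\log(1/\delta)\log\log(1/\delta)\big).$$
Taking $\delta=\epsilon/\Gamma$ fools every function with $\gamma(f)\le\Gamma$ to error $\epsilon$. The dependence on $n$ and $m$ is optimal, and the remaining term is optimal up to its $\log\log$ factor. Each output symbol can be computed in space linear in the seed length.

A hypothesis on one order would not suffice for such a bound. Permutation branching programs with one accepting state have $\gamma_2(f,A)\le1$ for every prefix $A$, whatever their width. Yet Hoza, Pyne, and Vadhan [HPV21] showed that they require seed length $\tilde\Omega(\log n\cdot\log(1/\epsilon))$.

### 1.2 Applications

For commutative programs of polynomial width and inverse polynomial error, the seed length is $O(\log n\log\log n)$. Equivalently, this many bits suffice to sample a product of $n$ independent elements of any commutative monoid of polynomial size, to within $1/\mathrm{poly}(n)$ in total variation.

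The generator also fools arbitrary functions of several halfspaces with arbitrary real weights, and products of commuting contractions in any dimension. In data streams, it derandomizes every order-invariant sketch with an overhead of $O(\log\log n)$. The overhead in [JW18] was $O((\log\log n)^2)$, and that result applied to linear sketches.

### 1.3 Our Techniques

**Prior Generators.** The generator of [GKM18] alternates between two reductions. One shrinks the alphabet. The other hashes the variables into buckets and treats the seed of each bucket as a new variable. The analysis depends on the total variance of a Fourier shape, and shapes of high variance are handled by a separate construction. Each bucket needs a high degree of independence, so the new alphabet is very large. Shrinking it again in every round costs the second $\log\log$ factor.

**Our Generator.** We keep this outline, and our alphabet reduction is essentially that of [GMRTV12, GY20, GKM18]. We change the reduction in the number of variables in two ways. First, a sparse random set $R$ of variables stays fully independent and passes to the next round. Second, the buckets are only pairwise independent, and a single string of higher independence is added across all of them. The new alphabet is then only quadratically larger, so one alphabet reduction per round suffices. Every old variable depends on a single new variable, so $\gamma$ does not increase.

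**The Stopping Rule.** Our analysis builds on the decomposition of Forbes and Kelley [FK18], from the study of bounded independence plus noise [HLV18]. They read each Fourier character from left to right and stop when its degree reaches a threshold. Our noise set $R$ has density $n^{-\Omega(1)}$, so the threshold would have to be $n^{\Omega(1)}$. We cannot afford that much independence.

We therefore also stop a character once it has accumulated $k$ collisions under the hash function. Characters with at most $k$ collisions are exactly orthogonal under our distribution, even when their degree is polynomial in $n$. A fixed character avoids $R$ and gets stopped with probability only $n^{-\Omega(k)}$. Parseval's identity then bounds the error.

**The Last Round.** When only polylogarithmically many variables remain, the generator of [INW94] loses only a $\log\log$ factor, and we use it to finish.

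## 2 Preliminaries

Logarithms are to base 2, and $U$ denotes a uniform input. Unless stated otherwise, $\Sigma=\{0,1\}^b$ and $m=2^b$. For $\alpha\in\Sigma^n$, let $\chi_\alpha(x)=(-1)^{\langle\alpha,x\rangle}$, and let $\operatorname{supp}\alpha=\{i:\alpha_i\neq0\}$. A vector-valued function $u$ has an expansion $u=\sum_\alpha\hat u(\alpha)\chi_\alpha$, with $\sum_\alpha\|\hat u(\alpha)\|_2^2=\mathbb E\|u(U)\|_2^2$.

**Fact 1.** For all $f,g$ and scalars $a$, we have $\max_x|f(x)|\le\gamma(f)$, $\gamma(af)=|a|\gamma(f)$, $\gamma(f+g)\le\gamma(f)+\gamma(g)$, and $\gamma(fg)\le\gamma(f)\gamma(g)$.

*Proof.* The first claim follows from Cauchy–Schwarz, and the second from scaling. For the third, rescale each factorization so that its two sides have the same norm bound, and concatenate. For the last, take tensor products. ∎

**Fact 2.** A sequence of $2^\nu$ uniform elements of $\{0,1\}^b$ that is $k$-wise independent can be generated from $k\max\{\nu,b\}$ bits, by evaluating a random polynomial of degree less than $k$.

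**Fact 3 ([BR94]).** Let $k\ge4$ be even. Let $Z$ be a sum of $k$-wise independent random variables in $[0,1]$, with mean $\mu$. For every $a>0$,
$$\Pr[|Z-\mu|\ge a]\le8\left(\frac{k\mu+k^2}{a^2}\right)^{k/2}.$$

**Fact 4 (powers of the graphs of [GG81]).** For every even $r$ and $0<\lambda\le1/2$, there is a $2^d$-regular graph on $\{0,1\}^r$, with $d=O(\log(1/\lambda))$ even, whose normalized adjacency operator has norm at most $\lambda$ on mean-zero functions. Neighbors can be computed in polynomial time and space $O(r+d)$.

### 2.1 Local Maps and Reductions

A map $\phi:(\Sigma')^{n'}\to\Sigma^n$ is *local* if each output symbol depends on at most one input symbol. That is, $\phi(z)_i=\phi_i(z_{\pi(i)})$ for some $\pi:[n]\to[n']$. Many outputs may use the same input.

**Lemma 1.** If $\phi$ is local, then $\gamma(f\circ\phi)\le\gamma(f)$. If $f$ has width $w$ in every order, then so does $f\circ\phi$.

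*Proof.* For $A'\subseteq[n']$, a factorization of $f$ across $\pi^{-1}(A')$ gives a factorization of $f\circ\phi$ across $A'$ with the same norm bounds. For the second claim, fix an order of $[n']$. Read the sets $\pi^{-1}(j)$ in that order, and merge the steps within each set. ∎

**Definition 2.** A *reduction with error $\rho$* is a random local map $\phi:(\Sigma')^{n'}\to\Sigma^n$ such that, for uniform $Z$ independent of $\phi$ and for every $f$,
$$|\mathbb Ef(\phi(Z))-\mathbb Ef(U)|\le\rho\,\gamma(f).$$
Its *cost* is the number of random bits used to choose $\phi$.

Suppose $G$ is a $\delta$-generator for $(\Sigma')^{n'}$. By Lemma 1, applied for each fixed $\phi$, the composition $\phi\circ G$ with independent seeds is a $(\rho+\delta)$-generator for $\Sigma^n$.

## 3 Stopping a Fourier Expansion

In this section we prove the estimate used for both of our reductions. It extends the argument of [FK18] to a general, random stopping rule.

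Call a family $\mathcal F$ of subsets of $[n]$ *hereditary* if it contains $\emptyset$ and is closed under taking subsets. Its *boundary* is
$$\partial\mathcal F=\{S\notin\mathcal F:\ S\setminus\{\max S\}\in\mathcal F\}.$$

**Lemma 2.** Let $\theta,\omega$, and $X\in\Sigma^n$ be finitely supported random variables such that the coordinates of $X$ are independent conditioned on $(\theta,\omega)$. Let $\mathcal F_\theta$ be a hereditary family determined by $\theta$, and put $\xi(\alpha)=\mathbb E[\chi_\alpha(X)\mid\theta,\omega]$. Suppose that:

1. $\mathbb E[\xi(\alpha)\xi(\alpha')\mid\theta]=0$ whenever $\alpha\ne\alpha'$ both have support in $\mathcal F_\theta\cup\partial\mathcal F_\theta$.
2. $\mathbb E\big[\xi(\alpha)^2\,\mathbf 1[\operatorname{supp}\alpha\in\partial\mathcal F_\theta]\big]\le\eta$ for every fixed $\alpha$.

Then $|\mathbb Ef(X)-\mathbb Ef(U)|\le n\sqrt\eta\,\gamma(f)$ for every $f$.

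*Proof.* For each $i\in[n]$, fix a factorization
$$f(x)=u^i(x_{\le i})\cdot v^i(x_{>i}),\qquad\|u^i\|_2\le1,\quad\|v^i\|_2\le\gamma(f).$$
These do not depend on $\theta$. They satisfy $\hat f(\alpha)=\hat u^i(\alpha_{\le i})\cdot\hat v^i(\alpha_{>i})$. We identify $\beta\in\Sigma^i$ with its extension by zeros. Let $B_i$ be the set of $\beta\in\Sigma^i$ with $\beta_i\neq0$ and $\operatorname{supp}\beta\in\partial\mathcal F_\theta$.

If $\operatorname{supp}\alpha\in\mathcal F_\theta$, then no prefix $\alpha_{\le i}$ lies in $B_i$. Otherwise exactly one does, namely the first whose support is outside $\mathcal F_\theta$. Grouping the Fourier expansion by this prefix gives
$$f(x)=\sum_{\operatorname{supp}\alpha\in\mathcal F_\theta}\hat f(\alpha)\chi_\alpha(x)+\sum_{i=1}^n\Big(\sum_{\beta\in B_i}\hat u^i(\beta)\chi_\beta(x_{\le i})\Big)\cdot v^i(x_{>i}).\tag{1}$$

Substitute $x=X$. Since $\xi(0)=1$, the first hypothesis with $\alpha'=0$ shows that the first sum has expectation $\hat f(0)=\mathbb Ef(U)$.

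Given $(\theta,\omega)$, the vectors $X_{\le i}$ and $X_{>i}$ are independent. The conditional expectation of the $i$-th term of the second sum is therefore at most $\gamma(f)\|Y_i\|_2$ in absolute value, where
$$Y_i=\sum_{\beta\in B_i}\hat u^i(\beta)\,\xi(\beta).$$
By the first hypothesis, the cross terms in $\mathbb E[\|Y_i\|_2^2\mid\theta]$ vanish. The second hypothesis and Parseval's identity then give
$$\mathbb E\|Y_i\|_2^2=\sum_{\beta\in\Sigma^i}\|\hat u^i(\beta)\|_2^2\;\mathbb E\big[\xi(\beta)^2\,\mathbf 1[\beta\in B_i]\big]\le\eta .$$
Thus $\mathbb E\|Y_i\|_2\le\sqrt\eta$. Summing over $i$ proves the lemma. ∎

## 4 The Generator

We now describe the two reductions and the last round. Each takes an integer accuracy parameter $L$.

### 4.1 Reducing the Number of Variables

Let $n=2^\nu$ and $\Sigma=\{0,1\}^\nu$. We identify both $[n]$ and $\Sigma$ with the field $\mathbb F_{2^\nu}$. Set
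$$t=2^{\lfloor\nu/6\rfloor},\qquad k=2\left\lceil\frac{4L}{\log t}\right\rceil .$$
The reduction is given in Figure 2.

> **Reduce-Variables**
>
> 1. Split $[n]$ into $n/t$ fixed rows of length $t$. Choose one uniform position in each row, $k$-wise independently across rows. Let $R$ be the set of chosen positions.
> 2. Choose a $2k$-wise independent hash function $h:[n]\to[t^5]$ and a $6k$-wise independent string $y\in\Sigma^n$. The choices of $R$, $h$, and $y$ are independent.
> 3. Create one new variable in $\Sigma^2$ for each row, and one new variable $(p_j,q_j)\in\Sigma^2$ for each bucket $j\in[t^5]$.
> 4. For $i\in R$, let $x_i$ be the first half of the variable of its row. For $i\notin R$, let
> $$x_i=y_i+p_{h(i)}+i\cdot q_{h(i)} .$$

**Figure 2:** Reducing the number of variables.

For fixed $R,h,y$, this is a local map. Since $t^6\le n$, it has at most $2n/t$ input variables. We pad their number to exactly $2n/t=2^{\nu'}$, where $\nu'=\nu-\lfloor\nu/6\rfloor+1$.

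**Lemma 3.** Suppose $L\ge\nu$ and $t\ge256L^2$. Then Reduce-Variables is a reduction with error $3\cdot2^{\nu-L}$ and cost $O(L)$.

*Proof.* By Fact 2 the cost is $O(k\nu)$. This is $O(L)$, because $\nu\le12\log t$ and $\nu\le L$.

Let $X$ be the output when the new variables are uniform. We apply Lemma 2 with $\theta=(R,h)$, and with $\omega$ consisting of $y$ and the bucket variables. Given $(\theta,\omega)$, the coordinates outside $R$ are fixed, and those in $R$ are independent and uniform. Hence
$$\xi(\alpha)=\chi_\alpha(X)\,\mathbf 1[\operatorname{supp}\alpha\cap R=\emptyset].\tag{2}$$

For $S\subseteq[n]$, let $c(S)=|S|-|h(S)|$ be its number of collisions. Adding an element to $S$ increases $c(S)$ by zero or one. So the family
$$\mathcal F_\theta=\{S:\ |S|<t^2\text{ and }c(S)<k\}$$
is hereditary, and every $S\in\mathcal F_\theta\cup\partial\mathcal F_\theta$ has $|S|\le t^2$ and $c(S)\le k$. The next two claims verify the hypotheses of Lemma 2.

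**Claim 1.** Fix $\theta$. If $\alpha\ne\alpha'$ have supports $S,S'$ with $c(S),c(S')\le k$, then $\mathbb E[\xi(\alpha)\xi(\alpha')\mid\theta]=0$.

*Proof.* By (2), we may assume that $S$ and $S'$ avoid $R$. Then $\xi(\alpha)\xi(\alpha')=\chi_\beta(X)$, where $\beta=\alpha+\alpha'\ne0$.

Suppose first that some bucket $j$ contains exactly one or two elements of $\operatorname{supp}\beta$. Condition on $y$ and on all the other bucket variables. Over the choice of $(p_j,q_j)$, these one or two coordinates of $X$ are independent and uniform. So $\chi_\beta(X)$ has mean zero.

Otherwise, every bucket that meets $\operatorname{supp}\beta$ contains at least three of its elements. Suppose such a bucket contains $a$ elements of $S$ and $a'$ elements of $S'$. Then $a+a'\ge3$, and the bucket contributes at least $a+a'-2\ge(a+a')/3$ to $c(S)+c(S')$. Summing over these buckets,
$$|\operatorname{supp}\beta|\le3\big(c(S)+c(S')\big)\le6k .$$
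Now condition on the bucket variables. Since $y$ is $6k$-wise independent, $\chi_\beta(X)$ again has mean zero. ∎

**Claim 2.** For every fixed $S\subseteq[n]$, we have $\Pr[S\in\partial\mathcal F_\theta\text{ and }S\cap R=\emptyset]\le8t^{-k/4}$.

*Proof.* If $|S|>t^2$, the event is impossible.

Suppose $|S|=t^2$. Then $|S\cap R|$ is a sum of $k$-wise independent indicators, one for each row, and its mean is $t$. We have $4\le k\le8L\le\sqrt t/2$. By Fact 3,
$$\Pr[S\cap R=\emptyset]\le8\left(\frac{kt+k^2}{t^2}\right)^{k/2}\le8\left(\frac{2k}{t}\right)^{k/2}\le8t^{-k/4}.$$

Suppose $|S|<t^2$. Then $S\in\partial\mathcal F_\theta$ requires $c(S)\ge k$. In that case there are distinct $i_1,\dots,i_k\in S$, and elements $j_r\in S$ with $j_r<i_r$, such that $h(i_r)=h(j_r)$ for every $r$. Any such list of pairs is a forest with $k$ edges and at most $2k$ vertices. Its $k$ equalities therefore hold with probability $t^{-5k}$. There are at most $|S|^{2k}\le t^{4k}$ lists, so $\Pr[c(S)\ge k]\le t^{-k}$. ∎

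By (2) and the two claims, Lemma 2 applies with $\eta=8t^{-k/4}\le8\cdot2^{-2L}$. The error is at most $n\sqrt\eta\le3\cdot2^{\nu-L}$. ∎

### 4.2 Reducing the Alphabet

The previous step doubles the length of a symbol. To shorten it, we give each variable its own small list of values. Let $n=2^\nu$ and $1\le b'\le b$, and view $\{0,1\}^{b'}$ as a subset of $\Sigma=\mathbb F_{2^b}$. Put $k=\lceil2L/b'\rceil$. The reduction **Reduce-Alphabet** chooses uniform pairs $(p_i,q_i)\in\Sigma^2$, $2k$-wise independently over $i\in[n]$. It maps $z\in(\{0,1\}^{b'})^n$ to
$$x_i=p_i+q_iz_i .$$

**Lemma 4.** Reduce-Alphabet is a reduction with error $2^{\nu-L}$ and cost $O((L/b'+1)(b+\nu))$.

*Proof.* The cost follows from Fact 2. Apply Lemma 2 with $\theta$ constant, $\omega=(p_i,q_i)_{i\le n}$, and $\mathcal F=\{S:|S|<k\}$. The boundary consists of the sets of size $k$. We have
$$\xi(\alpha)=\prod_i\xi_i(\alpha_i),\qquad\text{where }\ \xi_i(\sigma)=\mathbb E_{z}\,\chi_\sigma(p_i+q_iz).$$

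For $z\ne z'$, the values $p_i+q_iz$ and $p_i+q_iz'$ are independent and uniform. So if $\sigma,\sigma'$ are not both zero, only the terms with $z=z'$ contribute to $\mathbb E[\xi_i(\sigma)\xi_i(\sigma')]$. This gives
$$\mathbb E[\xi_i(\sigma)\xi_i(\sigma')]=2^{-b'}\,\mathbf 1[\sigma=\sigma'].$$

If $\alpha,\alpha'$ have supports of size at most $k$, then $\xi(\alpha)\xi(\alpha')$ involves at most $2k$ of the pairs. Its expectation thus factors over the coordinates. It is zero when $\alpha\ne\alpha'$. It equals $2^{-b'k}\le2^{-2L}$ when $\alpha=\alpha'$ has support of size $k$. Hence Lemma 2 applies with $\eta=2^{-2L}$. ∎

### 4.3 The Last Round

The following is the generator of [INW94]. We include its short analysis in terms of $\gamma$.

**Lemma 5.** There is an explicit $2^{\nu-L}$-generator for $(\{0,1\}^b)^{2^\nu}$ with seed length $b+O(\nu L)$.

*Proof.* Let $\lambda=2^{-L}$. Let $G_0$ output the first $b$ bits of a seed of length $2\lceil b/2\rceil$. Given $G_j$, take the graph of Fact 4 on its seeds, and write $N(s,e)$ for the $e$-th neighbor of $s$. Define
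$$G_{j+1}(s,e)=\big(G_j(s),\,G_j(N(s,e))\big).$$
Suppose $G_j$ is a $\delta_j$-generator, where $\delta_0=0$.

Let $f$ have $2^{j+1}$ variables. Factoring $f$ across its two halves gives $f(G_j(s),G_j(s'))=u(s)\cdot v(s')$, with $\|u\|_2\le1$ and $\|v\|_2\le\gamma(f)$. Replacing a random edge $(s,s')$ by two independent seeds changes the expectation by at most
$$\lambda\sum_r\big(\mathbb E|u_r|^2\big)^{1/2}\big(\mathbb E|v_r|^2\big)^{1/2}\le\lambda\,\gamma(f).$$
We then replace the two halves by uniform strings, one at a time. Fixing one half does not increase $\gamma$, by Lemma 1. Therefore $\delta_{j+1}\le2\delta_j+\lambda$, and $\delta_\nu\le2^\nu\lambda$. ∎

### 4.4 The Full Construction

Let $\ell=\lceil\log(8/\delta)\rceil$. At every point in Figure 3, we have $2^\nu$ variables of $b$ bits each. Each operation uses
$$L=\ell+2\nu+b,$$
computed from the values of $\nu$ and $b$ just before that operation.

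> **The Generator**
>
> 1. Pad the number of variables to $2^\nu$, with $\nu\ge1$. If $b<\nu$, pad each symbol to $\nu$ bits.
> 2. While $b>\nu$, apply Reduce-Alphabet with $b'=\max\{\lceil b/2\rceil,\nu\}$.
> 3. While $2^{\lfloor\nu/6\rfloor}\ge256L^2$:
>    - Apply Reduce-Variables, leaving $2^{\nu'}$ variables of $2\nu$ bits.
>    - Apply Reduce-Alphabet, leaving $2^{\nu'}$ variables of $\nu'$ bits.
> 4. Generate the remaining variables by Lemma 5, and apply the chosen local maps in reverse order.

**Figure 3:** Our main generator. All operations use independent seeds.

We have $b=\nu$ at the start of each iteration of Step 3. The loop condition forces $\nu\ge48$, and hence
$$\tfrac56\nu\le\nu'\le\tfrac56\nu+2\le\tfrac78\nu.\tag{3}$$
In particular, the loop terminates.

**Theorem 1.** For all $n$, $m=2^b$, and $0<\delta\le1/4$, there is an explicit $\delta$-generator for $\Sigma^n$ with seed length
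$$s=O\big(\log(nm)+\log(1/\delta)\log\log(1/\delta)\big).$$
Any one output symbol can be computed in time $\mathrm{poly}(s)$ and space $O(s)$.

*Proof.* Padding introduces no error, and the errors of the other operations add. By Lemmas 4 and 5, each call to Reduce-Alphabet, and also Step 4, has error at most
$$2^{\nu-L}=2^{-\ell}\,2^{-\nu-b}.$$
By Lemma 3, each call to Reduce-Variables has at most three times this error.

The calls in Step 2 have distinct values of $b$, so they contribute at most $2^{-\ell}$ in total. The calls of each type in Step 3 have distinct values of $\nu$, so the two types contribute at most $3\cdot2^{-\ell}$ and $2^{-\ell}$. Step 4 contributes at most $2^{-\ell}$. The total is at most $6\cdot2^{-\ell}\le\delta$.

The bounds on seed length, time, and space are proved in Lemmas 6 and 7 below. ∎

**Remark 1.** The theorem extends to any alphabet size $m$. Generate symbols of $\lceil\log(4nm/\delta)\rceil$ bits with a $(\delta/2)$-generator, and reduce them modulo $m$. This map is local. On uniform input, its output is within $\delta/4$ of uniform in total variation. Since $|f|\le\gamma(f)$, the additional error is at most $\delta\gamma(f)/2$.

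## 5 Seed Length, Time and Space

**Lemma 6.** The generator of Figure 3 uses $O(\log(nm)+\ell\log\ell)$ random bits.

*Proof.* Every call to Reduce-Alphabet has $b+\nu\le4b'$. In Step 2 this holds because $\nu<b\le2b'$, and in Step 3 it follows from (3). By Lemmas 3 and 4, an iteration of either loop therefore costs $O(\ell+b)$, where $b$ is the symbol length at the start of that iteration.

Within each loop, these values of $b$ decrease geometrically from $O(\log(nm))$. The iterations with $b>\ell$ thus cost $O(\log(nm))$ in total. There are $O(\log\ell)$ iterations with $b\le\ell$, and each costs $O(\ell)$.

When Step 3 ends, we have $b=\nu$ and $2^{\lfloor\nu/6\rfloor}<256(\ell+3\nu)^2$. Hence $\nu=O(\log\ell)$, and Step 4 costs $O(\ell\log\ell)$. ∎

As usual, we regard the irreducible polynomials defining the fields as part of the description of the generator.

**Lemma 7.** Given the seed and $i\in[n]$, the $i$-th output symbol can be computed in time $\mathrm{poly}(s)$ and space $O(s)$.

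*Proof.* All the maps are local, so the symbol depends on one variable at each level. Its index is determined by $R$ and $h$ at that level. We first compute and store these indices. By (3), they occupy $O(\log n)$ bits in total.

We then compute the one required symbol of the generator of Lemma 5, using at most $\nu$ neighbor computations. Finally, we pass this symbol back through the local maps. Each map needs a constant number of field operations and polynomial evaluations, and the workspace can be reused. ∎

## 6 Consequences

### 6.1 Branching Programs and Protocols

**Corollary 1.** There is an explicit generator with seed length $O(\log(nm)+\log(w/\epsilon)\log\log(w/\epsilon))$ that $\epsilon$-fools:

1. every function of width $w$ in every order, and in particular every commutative program of width $w$;
2. every Boolean function with a deterministic protocol of at most $\log w$ bits under every partition of its variables.

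*Proof.* Fix $A\subseteq[n]$. In the first case, use an order that reads $A$ first. Let $u(x_A)$ be the indicator vector of the state reached. Let $v(x_{[n]\setminus A})\in\{0,1\}^w$ record the states from which the rest of the input is accepted. This shows $\gamma(f)\le\sqrt w$.

In the second case, $f$ is a sum of at most $w$ indicators of rectangles, each with $\gamma_2\le1$. So $\gamma(f)\le w$. In both cases, apply Theorem 1 with $\delta=\epsilon/w$. ∎

The accepting set of a commutative program is arbitrary. Its final state is therefore preserved to within $\epsilon$ in total variation.

The acceptance probability of a public-coin protocol is an average of deterministic protocols. By repetition, a bounded-error protocol of cost $c$ can be given error $\epsilon/4$ at cost $O(c\log(1/\epsilon))$. However, the resulting approximation may depend on the partition, so Corollary 1 does not by itself cover randomized protocols.

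### 6.2 Fourier Shapes and Halfspaces

**Corollary 2.** Seed length $O(\log(nm)+\log(1/\epsilon)\log\log(1/\epsilon))$ suffices to $\epsilon$-fool every function
$$f(x)=p^{\mathsf T}M_1(x_1)\cdots M_n(x_n)\,q,$$
where $p,q$ are unit vectors, the matrices have spectral norm at most one, and matrices with different indices commute. The dimension is unrestricted. Dimension one gives the Fourier shapes.

*Proof.* Given $A$, move the matrices with indices in $A$ to the left. Then $f$ is a product of two vectors of norm at most one, so $\gamma(f)\le1$. ∎

A *halfspace* over $\Sigma^n$ is a function $\mathbf 1[\sum_ig_i(x_i)\ge\tau]$, for arbitrary $g_i:\Sigma\to\mathbb R$ and $\tau\in\mathbb R$.

**Corollary 3.** Let $K=d\log(2nb+6)+\log(1/\epsilon)$. Seed length $O(b+K\log K)$ suffices to $\epsilon$-fool every Boolean function of $d$ halfspaces. For one halfspace over $\{0,1\}^n$, this is $O(\log(n/\epsilon)\log\log(n/\epsilon))$.

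*Proof.* Across any partition, a halfspace has the form $\mathbf 1[P\ge Q]$, where $P$ depends on one side and $Q$ on the other. Replace their values by ranks. We may then assume that $P$ and $Q$ are integers with $r=nb+1$ binary digits. Reading the digits from the most significant,
$$\mathbf 1[P\ge Q]=\mathbf 1[P=Q]+\sum_{j=1}^r\mathbf 1[P_{<j}=Q_{<j}]\,P_j(1-Q_j).$$
An equality test is a product of two standard basis vectors, so each term has $\gamma_2\le1$. A halfspace thus has $\gamma\le nb+2$, and its complement has $\gamma\le nb+3$.

A Boolean function of $d$ halfspaces is a sum of at most $2^d$ products of $d$ halfspaces or complements. By Fact 1, it has $\gamma\le(2nb+6)^d$. Now apply Theorem 1. ∎

### 6.3 Derandomizing Streaming Algorithms

Consider a one-pass algorithm on a stream of updates to items in $[n]$. Its randomness is a uniformly random function $H:[n]\to\{0,1\}^b$. While processing an update to item $i$, it may read only $H(i)$. Its output is a function of its final memory.

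We call the algorithm *order-invariant* if, for every $H$, its output is unchanged by any permutation of the stream that preserves the order of the updates to each item. Its memory may still depend on the order.

When the memory is large, we replace our last round by the following generator.

**Fact 5 ([NZ96]).** For every constant $C$ and all sufficiently large $S$, there is an explicit generator that stretches $O(S)$ bits to $S^C$ bits and fools read-once branching programs of width $2^S$ with error $2^{-S^{2/3}}$. It runs in space $O(S)$.

**Theorem 2.** Suppose an order-invariant algorithm uses $S\ge\max\{b,\log n\}$ bits of memory, and fix a constant $c\ge1$. Then $H$ can be generated from $O(S\log(b+\log n))$ random bits so that, on every fixed stream, the output distribution changes by at most $n^{-c}$ in total variation. For $b=\mathrm{polylog}(n)$, the seed length is $O(S\log\log n)$.

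*Proof.* Fix the stream and a set of outputs. Let $f(H(1),\dots,H(n))$ indicate that the output lies in this set. As in [Ind06], we may group the updates by item. The groups can be placed in any order, so $f$ has width $2^S$ in every order. It suffices to fool all such functions with error $n^{-c}$. We may assume $n$ is sufficiently large.

If $S\le\log^2n$, Corollary 1 gives seed length $O(S\log S)=O(S\log\log n)$.

Otherwise, run Steps 1–3 of Figure 3 with $\delta=2^{-S-1}n^{-c}$, so that $\ell=O(S)$. These steps change the expectation of $f$ by at most $n^{-c}/2$. They consist of $O(\log(b+\log n))$ reductions, each of cost $O(S)$.

There remain $S^{O(1)}$ variables of $O(\log S)$ bits each. By Lemma 1, for every choice of the local maps, the resulting function still has width $2^S$. Reading its input one bit at a time needs width at most $2^{2S}$. Fact 5 fools it with $O(S)$ further bits and error at most $2^{-S^{2/3}}\le n^{-c}/2$. ∎

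The theorem covers any sketch whose updates commute, linear or not. For a linear sketch with $k\le\mathrm{poly}(n)$ counters of $O(\log n)$ bits and independent entries, each sampled from $O(\log n)$ bits, we treat each matrix entry as a separate item. The seed length is then $O(k\log n\log\log n)$.

## 7 Lower Bounds

We close by checking that each parameter must appear in the seed length, even for commutative programs. The arguments are standard.

**Theorem 3.** Let $w\ge2$ and $\epsilon<1/2$. If $G:\{0,1\}^s\to\Sigma^n$ $\epsilon$-fools all commutative programs of width $w$, then
$$s\ge\min\Big\{nb,\ \tfrac14\big(\log(nmw/\epsilon)-2\big)\Big\}.$$

*Proof.* Assume $s\le nb-1$. We use four tests.

A commutative program of width $2^{s+1}$ can record the first $s+1$ input bits, by adding them into separate positions of a vector over $\mathbb F_2$. The generator produces at most half of their possible values. Hence $s>\log w-1$.

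A commutative program of width two can test equality with a fixed output of $G$. Its advantage is at least $2^{-s}-2^{-nb}\ge2^{-s-1}$. Hence $s\ge\log(1/\epsilon)-1$.

If $2^s<nb$, then some nonzero parity vanishes on every output of $G$. Parities have width two, so $s\ge\log n$.

If $s<b$, then the first symbol takes at most half of its possible values. A program of width two detects this, so $s\ge\log m$.

Adding the four inequalities proves the theorem. ∎

## 8 Conclusion

We have shown that order-invariance alone reduces the seed length for small-space computation to within one $\log\log$ factor of optimal. We do not remove that factor. Doing so would give optimal generators for halfspaces as well, which remains open. The factor arises both from the number of rounds and from the last round. A natural first case is therefore $\mathrm{poly}(\ell)$ variables with error $2^{-\ell}$.

It would also be interesting to replace deterministic communication in Corollary 1 by bounded-error randomized communication. Finally, Theorem 2 does not cover streaming algorithms that are correct on every order but whose outputs depend on the order. We do not know whether these can be derandomized with a similarly small overhead.
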